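\documentclass[oneside,english,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Compactness for constant $Q/R$ curvature]{A compactness result for metrics with constant $Q/R$ curvature up to dimension $24$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed $n$-dimensional Riemannian manifold which is not conformal to the round sphere. Consider the metrics conformal to $g$ with positive scalar curvature $R$ for which the quotient $Q/R$, where $Q$ is the $Q$-curvature, equals a given positive constant. It is known that this set can be non compact when $n\ge25$. We prove that it is compact when $3\le n\le24$. We also obtain compactness in every dimension if $M$ is locally conformally flat, or if the Weyl tensor and its gradient have no common zero.
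\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge3$, with scalar curvature $R_g$ and Schouten tensor $A_g$. Its $Q$-curvature is
\[
Q_g=-\Delta_gJ_g+\frac n2J_g^2-2|A_g|^2,\qquad J_g=\tr_gA_g=\frac{R_g}{2(n-1)}.
\]
In \cite{GWW} Ge, Wang and Wei introduced the problem of finding a conformal metric with positive scalar curvature and constant quotient $Q/R$. If $n\ge5$ and the metric is written as $\phi^{\frac4{n-4}}g$, a positive quotient corresponds to the fourth order equation
\begin{equation}\label{eq:QR}
P_g\phi+\lambda\,\phi^{\frac2{n-4}}L_g\big(\phi^{\frac{n-2}{n-4}}\big)=0,\qquad\lambda>0.
\end{equation}
Here $P_g$ is the Paneitz operator and $L_g=\Delta_g-c_nR_g$, with $c_n=\frac{n-2}{4(n-1)}$.

Existence results are given in \cite{GWW}, and entire solutions on $\R^n$ are studied by Lu \cite{Lu}. The next question is whether the solutions form a compact set when $M$ is not the round sphere. For the Yamabe equation this is true if $n\le24$, by Khuri, Marques and Schoen \cite{KMS}, and false if $n\ge25$, by Brendle \cite{B2} and Brendle and Marques \cite{BM}. For constant $Q$-curvature, after the works of G. Li \cite{GLi} and of Y.Y. Li and Xiong \cite{LX}, compactness up to dimension $24$ was obtained by Gong, Kim and Wei \cite{GKW}. Critical dimensions have recently been found also for the $Q$-curvatures of higher order \cite{GKW2} and for the boundary Yamabe problem \cite{GKMW}. In all these equations the nonlinear term is a power of the unknown, whereas in (\ref{eq:QR}) it contains second derivatives.

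For the $Q/R$ problem, C. Li, Wang and Wei \cite{LWW} constructed examples of non compactness for every $n\ge25$. To our knowledge, compactness in lower dimensions has remained open, and our aim is to prove it. With no additional effort we can treat the problem
\begin{equation}\label{eq:P}
Q_{g_u}=bJ_{g_u}+b_0,\qquad J_{g_u}>0,\qquad g_u:=u^{\frac4{n-2}}g,
\end{equation}
where $b,b_0\ge0$ are constants with $b+b_0>0$. The $Q/R$ problem is the case $b_0=0$.

\begin{thm}\label{thm:main}
Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge3$, not conformally diffeomorphic to the round sphere. Assume one of the following conditions:
\begin{enumerate}
\item[(i)] $n\le24$;
\item[(ii)] $(M,g)$ is locally conformally flat;
\item[(iii)] the Weyl tensor satisfies $|W_g|+|\nabla W_g|>0$ on $M$.
\end{enumerate}
Then for every $k$ there is $C=C(M,g,b,b_0,k)$ such that all smooth positive solutions of (\ref{eq:P}) satisfy
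\[
C^{-1}\le u\le C\quad\text{and}\quad\|u\|_{C^k(M)}\le C.
\]
\end{thm}

By \cite{LWW}, the range in (i) is optimal for the $Q/R$ problem. The case $b=0$ is the constant $Q$-curvature equation, for which we claim no novelty.

The proof follows a general scheme that Ghimenti and Micheletti \cite{GM}, building on \cite{KMS} and on Kim, Musso and Wei \cite{KMW}, used for scalar-flat metrics on manifolds with boundary. One corrects the bubble by a solution $\gamma$ of the linearized equation and proves a Pohozaev sign condition. Here the Pohozaev quantity splits into a part which can be evaluated and a part which is only shown to be a nonnegative quadratic form. The first part is the quadratic form of \cite{KMS}. The second is an integral of the squared trace-free Schouten tensor of the corrected bubble against a weight which changes sign. We convert it into an integral of the Weyl tensor, in which $\gamma$ no longer appears, and we prove that it is nonnegative for $n\le24$.

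A second ingredient replaces the theory of isolated simple blow up points. Every solution of (\ref{eq:P}) is a supersolution of the Yamabe equation with the sharp constant. By convexity, whatever happens away from the highest bubble then enters the Pohozaev identity with a favourable sign, and estimates in mean are enough. This can be seen as a quantitative form of a rigidity theorem of Hang and Wang \cite{HW}. Besides standard tools we use two deep results, recalled as Theorems \ref{thm:KMS} and \ref{thm:PMT}: the positivity of the form of \cite{KMS}, and the positive mass theorem.

Section \ref{sec:prel} contains the notation, the approximation of a blowing up sequence and the Pohozaev type inequality. The correction term is described in Section \ref{sec:gamma}. The sign condition is proved in Section \ref{sec:23} for $n\le23$ and in Section \ref{sec:24} for $n=24$. In Section \ref{sec:proof} we prove Theorem \ref{thm:main}. The Appendix contains the proofs of a Liouville theorem and of the derivative estimates.

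\section{Preliminaries and notations}\label{sec:prel}

\begin{rem}
Throughout the paper $a=\frac{n-2}2$, $p=\frac{n+2}{n-2}$, $\alpha=\frac{n^2-4}{2n}$, and repeated indices are summed. On $\R^n$ we set
\[
U=(1+|y|^2)^{-a},\qquad V=n(n+2)U^{p-1},\qquad\xi=\frac{|y|^2-1}{|y|^2+1},\qquad Z=\xi U.
\]
Then $-\Delta U=n(n-2)U^p$, $\Delta Z+VZ=0$ and $\int_{\R^n}U^pZ=0$. The solutions of $\Delta\psi+V\psi=0$ which vanish at infinity are spanned by $Z,\partial_1U,\dots,\partial_nU$ (see \cite{CL}). Hence
\begin{equation}\label{eq:nondeg}
\Delta\psi+V\psi=0,\quad\psi(\infty)=\psi(0)=0,\quad\nabla\psi(0)=0\quad\Longrightarrow\quad\psi=0.
\end{equation}
The metric $g_S=U^{2/a}|dy|^2$ is the round metric of curvature $4$ on $\Sp^n=\R^n\cup\{\infty\}$, and $\nabla^2_{g_S}\xi=-4\xi g_S$.

We call $\V_k$ the space of symmetric matrices $H(y)$ of homogeneous polynomials of degree $k$ with $H(y)y=0$ and $\tr H=0$. We fix a norm on it, and we put $\V=\bigoplus_{2\le k<a}\V_k$. For a field $h$ of symmetric matrices we write
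\[
S(h)=\partial_j\partial_lh_{jl},\qquad q(h)=\tfrac14|\partial h|^2-\tfrac12|\dv h|^2.
\]
\end{rem}

Multiplying all the solutions by the same constant, we may assume that the positive root of $\alpha J^2=bJ+b_0$ is $J=2n$. Then $b\le n^2-4$, and $g_S$ solves (\ref{eq:P}). Given a solution $u$, we denote by $E$ the trace-free part of $A_{g_u}$ and we set $D=J_{g_u}-2n$. Since $Q=-\Delta J+\alpha J^2-2|E|^2$, equation (\ref{eq:P}) reads
\begin{equation}\label{eq:D}
-\Delta_{g_u}D+\Big(\alpha J_{g_u}+\frac{b_0}{2n}\Big)D=2|E|^2.
\end{equation}
We apply the maximum principle to this equation, in the spirit of \cite{GuM}, and we obtain
\begin{equation}\label{eq:super}
D\ge0,\qquad-L_gu=n(n-2)u^p+aDu^p.
\end{equation}

\subsection{Blow up points}

The next two lemmas are proved in the Appendix.

\begin{lem}\label{lem:liouville}
Let $e^{2w}|dx|^2$ be a smooth metric on $\R^n$ with $Q=bJ+b_0$ and $J\ge2n$. Then $e^{aw(x)}=\lambda^aU(\lambda(x-\bar x))$ for some $\lambda>0$ and $\bar x\in\R^n$.
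\end{lem}

\begin{lem}\label{lem:der}
For every $j\ge1$ the solutions of (\ref{eq:P}) satisfy $|\nabla^j\log u|\le C_j(1+\max_Mu^{1/a})^j$.
\end{lem}

Suppose that $u_i$ are solutions with $u_i(x_i)=\max_Mu_i\to\infty$ and $x_i\to x_0$. We pass to subsequences whenever necessary. By \cite{LP} there are metrics $g_i=\Lambda_i^{2/a}g$, with $\Lambda_i(x_i)=1$ and $\nabla\Lambda_i(x_i)=0$, such that $\det g_i=1+O(|x|^n)$ in $g_i$-normal coordinates $x$ centered at $x_i$. The coordinates are defined on a fixed ball $|x|\le2r_0$. The metrics and the charts converge smoothly to a metric $g_0$ and a chart with the same properties at $x_0$. Omitting the index $i$, we set
\[
\e=u_i(x_i)^{-1/a},\qquad\hat g=\e^{-2}g_i,\qquad v=\e^au_i/\Lambda_i,\qquad y=x/\e.
\]
Thus $v^{2/a}\hat g=g_{u_i}$, $v(0)=1$ and $\nabla v(0)=0$. By Lemmas \ref{lem:liouville} and \ref{lem:der}, $v\to U$ in $C^\infty_{\rm loc}(\R^n)$.

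Let $\rho$ be the $\hat g$-distance from $x_i$, let $\varrho=1+\rho$, and let $B_t=\{\rho<t\}$. We regard $U$ and $V$ as functions on the whole of $M$, replacing $|y|$ by $\rho$. We write $\hat L$ and $\hat R$ for $L_{\hat g}$ and $R_{\hat g}$.

\begin{rem}
For $|y|\le2r_0/\e$ we have $\hat g=\exp h$, where $h(y)y=0$ and $\tr h=O(|\e y|^n)$. With $d=\lfloor a\rfloor$,
\[
h=\sum_{k=2}^dh_k+O(|\e y|^{d+1}),\qquad h_k\in\V_k,\quad|h_k|\le C\e^k.
\]
We put $h_*=h_a$ if $a\ge2$ is an integer, and $h_*=0$ otherwise. We define
\[
\theta^2=\e^{n-2}+\sum_{k=2}^d|h_k|^2,\qquad\eta(t)=t^{-1/4}+(\e t)^{1/4}.
\]
Since $d+1\ge a+\frac12$, for every $j\ge0$ we have
\begin{equation}\label{eq:h}
|\partial^jh|\le C_j\varrho^{-j}\min\{\theta\varrho^a,(\e\varrho)^2\},\qquad|\partial^j(h-h_*)|\le C_j\theta\varrho^{a-j}\eta(\varrho).
\end{equation}
The scalar curvature has the expansion (see \cite{B2,KMS})
\[
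\hat R=S(h)-\partial_j(h_{jk}\partial_lh_{kl})-q(h)+O\big(|h|^2|\partial^2h|+|h||\partial h|^2+\e^n\varrho^{n-2}\big),
\]
where the last error accounts for $\tr h$. Therefore
\begin{equation}\label{eq:R}
|\hat R|\le C\min\{\theta\varrho^{a-2},\e^2\},\qquad|\hat R-S(h_*)|\le C\theta\varrho^{a-2}\eta(\varrho).
\end{equation}
The vector field $h_{jk}\partial_lh_{kl}$ is tangent to the spheres $\partial B_r$, and $\int_{B_r}S(h)\,dy=-r^{-1}\int_{\partial B_r}\tr h$. So, with the Euclidean measure,
\begin{equation}\label{eq:mean}
r^{1-n}\int_{\partial B_r}\big(\hat R+q(h)\big)=O\big(\theta^2\varrho^{n-4}(\e\varrho)^2\big).
\end{equation}
Finally $dv_{\hat g}=(1+O((\e\varrho)^n))dy$ and, since $U$ and $Z$ are radial,
\begin{equation}\label{eq:radial}
\Delta_{\hat g}U=\Delta U+O(\e^n),\qquad\Delta_{\hat g}Z=\Delta Z+O(\e^n).
\end{equation}
\end{rem}

\subsection{An approximation in mean of the blowing up solutions}

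Set $\varphi=v-U$. By (\ref{eq:super}), on the whole of $M$,
\begin{equation}\label{eq:mu}
-\hat Lv=n(n-2)U^p+V\varphi+\mu,\qquad\mu:=\mathcal N+aDv^p,
\end{equation}
where $\mathcal N=n(n-2)(v^p-U^p-pU^{p-1}\varphi)$. By convexity $\mathcal N\ge0$, so $\mu\ge0$. We measure the size of $\mu$ by
\[
m=\int_M\varrho^{2-n}\mu\,dv_{\hat g}.
\]
At this stage no bound on $m$ is assumed.

Let $t_*\le C/\e$ be the least power of $2$ exceeding the diameter of $(M,\hat g)$. For $1\le t\le t_*$ we put $\|f\|_t=t^{-n}\int_{B_t}|f|\,dv_{\hat g}$. The conformal class contains a metric of positive scalar curvature, so $\G=(-\hat L)^{-1}$ exists. Its kernel is positive and bounded by $Cd_{\hat g}^{2-n}$. Hence
\begin{equation}\label{eq:pot}
\|\G f\|_t\le C\int_M(t+\rho)^{2-n}|f|\,dv_{\hat g},\qquad\text{and in particular}\quad\|\G\mu\|_t\le Cm.
\end{equation}
Sums over $s$ will run over the powers of $2$ in $[1,t_*]$. We have
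\begin{equation}\label{eq:sum}
\sum_s(t+s)^{2-n}s^{n-2-\sigma}\le C_\sigma t^{-\sigma}\qquad\text{for }0<\sigma<n-2.
\end{equation}

Let $\gamma_*$ be the function, homogeneous of degree $-a$, which solves $\Delta\gamma_*=c_nS(h_*)|y|^{2-n}$. On the unit sphere, $\gamma_*=-c_n(a^2-\Delta_{\Sp^{n-1}})^{-1}S(h_*)$. Fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $\{|y|\le1\}$ and to $0$ on $\{|y|\ge2\}$. We put $\chi_0=\chi(\e y/r_0)$ and $\tilde\gamma=(1-\chi)\chi_0\gamma_*$.

\begin{prop}\label{prop:approx}
For $1\le t\le t_*$, for every fixed $T\geq 1$ and for $i$ large,
\begin{align}
\|\varphi\|_t&\le C(\theta t^{-a}+m),&\|\varphi\|_{C^4(B_T)}&\le C_T(\theta+m),\label{eq:ap1}\\
\|\G(V\varphi)\|_t&\le Ct^{-1/4}(\theta t^{-a}+m),&\|\varphi-\tilde\gamma\|_t&\le C(\theta t^{-a}\eta(t)+m).\label{eq:ap2}
\end{align}
\end{prop}

\begin{proof}
By (\ref{eq:h}), (\ref{eq:R}) and (\ref{eq:radial}),
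\[
-\hat L(\chi_0U+\tilde\gamma)=n(n-2)U^p+O\big(\theta\varrho^{-a-2}\eta(\varrho)\big)\quad\text{on }M.
\]
Here we used $\e^a\le\theta$, and the fact that $\eta(\varrho)$ is bounded below where $\rho\le2$ or $\rho\ge r_0/\e$. We subtract this from (\ref{eq:mu}) and use (\ref{eq:pot}) and (\ref{eq:sum}) with $\sigma=a\pm\frac14$. The result is
\begin{equation}\label{eq:rep}
\|\varphi-\tilde\gamma-\G(V\varphi)\|_t\le C(\theta t^{-a}\eta(t)+m).
\end{equation}
Also $\|\tilde\gamma\|_t\le C\theta t^{-a}$. Given $T_0\ge1$, let
\[
\vartheta=\theta+\int_{B_{T_0}}|\varphi|,\qquad K=\sup_t\frac{\|\varphi\|_t}{\vartheta t^{-a}+m}<\infty.
\]
Since $V\le C\varrho^{-4}$,
\[
\|\G(V\varphi)\|_t\le C\vartheta t^{2-n}+C\sum_{s\ge T_0}(t+s)^{2-n}s^{n-4}\|\varphi\|_s\le C(1+KT_0^{-2})(\vartheta t^{-a}+m).
\]
Thus $K\le C+CKT_0^{-2}$. We fix $T_0$ so large that this gives $K\le C$.

The pairs $(\hat g,v)$ and $(|dy|^2,U)$ solve the same fourth order elliptic equation, and they are bounded in $C^\infty_{\rm loc}$. So on $B_{2T}$ the function $\varphi$ solves a linear elliptic equation with smoothly bounded coefficients, whose right hand side is $O(\theta)$ in $C^1$. Interior estimates give
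\[
\|\varphi\|_{C^4(B_T)}\le C_T\big(\theta+\|\varphi\|_{L^1(B_{2T})}\big)\le C_T(\vartheta+m).
\]
To prove (\ref{eq:ap1}) it remains to show that $\vartheta\le C(\theta+m)$. If not, along a subsequence $(\theta+m)/\vartheta\to0$ and $\varphi/\vartheta\to\psi$ in $C^3_{\rm loc}$, with $\int_{B_{T_0}}|\psi|=1$. By (\ref{eq:mu}) and (\ref{eq:radial}), on compact sets,
\begin{equation}\label{eq:phi}
\hat L\varphi+V\varphi=c_n\hat RU-\mu+O(\e^n).
\end{equation}
Since $\mu/\vartheta\to0$ in $L^1_{\rm loc}$, we get $\Delta\psi+V\psi=0$. Moreover $\|\psi\|_t\le Ct^{-a}$, so $\psi\to0$ at infinity by interior estimates. As $\psi(0)=0$ and $\nabla\psi(0)=0$, this contradicts (\ref{eq:nondeg}).

The first bound in (\ref{eq:ap2}) follows from (\ref{eq:ap1}), (\ref{eq:pot}) and (\ref{eq:sum}) with $\sigma=a+\frac14$ and $\sigma=\frac14$. The second then follows from (\ref{eq:rep}).
\end{proof}

\subsection{A Pohozaev type inequality}

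Let $r=|x|$. Let $G_i$ be the Green function of $L_{g_i}$ with pole at $x_i$, normalized by $r^{n-2}G_i\to1$ at the pole, and define $G_0$ in the same way. Uniformly in $i$ we have $G_i\ge C^{-1}d_{g_i}(x_i,\cdot)^{2-n}$ and
\begin{equation}\label{eq:green}
|\partial^j(G_i-r^{2-n})|\le Cr^{\frac52-n-j},\qquad j=0,1,2.
\end{equation}
For $0<\delta<r_0/2$ we set $\chi_\delta=\chi(x/\delta)$ and
\[
\Z=\chi_\delta Z+(1-\chi_\delta)\e^{n-2}G_i,\qquad F_\delta=\int_{r=\delta}\big(r^{2-n}\partial_rG_0-G_0\,\partial_rr^{2-n}\big)d\sigma_{g_0}.
\]
The flux $F_\delta$ is the one used by Brendle in \cite{B1}. With $C$ independent of $\delta$,
\begin{equation}\label{eq:Zsign}
|\Z|\le C\varrho^{2-n}\ \text{ on }M,\qquad\Z\ge C^{-1}\varrho^{2-n}\ \text{ on }M\smallsetminus B_2.
\end{equation}
When $a\ge2$ is an integer we define, for $H\in\V_a$,
\[
\I_*(H)=\int_{\Sp^{n-1}}\Big(q(H)+c_nS(H)\,(a^2-\Delta_{\Sp^{n-1}})^{-1}S(H)\Big).
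\]
In the other dimensions we put $\I_*(h_*)=0$.

\begin{prop}\label{prop:poho}
Fix $T\ge2$ and $\delta$. Then, as $i\to\infty$,
\begin{multline}\label{eq:poho}
\int_M\Z\mu\,dv_{\hat g}+F_\delta\e^{n-2}+c_n\I_*(h_*)\log\frac\delta{\e T}+c_n\int_{B_T}\big(q(h)U-\hat R\varphi\big)Z\,dy\\
\le\big(CT^{-1/4}+C\delta^{1/4}+o(1)\big)(\theta^2+m),
\end{multline}
where $C$ does not depend on $T$ and $\delta$.
\end{prop}

\begin{proof}
Put $\omega=\theta^2+m$. Testing (\ref{eq:mu}) with $\Z$ gives
\[
\int_M\Z\mu=-\int_Mv(\hat L\Z+V\Z)+4n\int_MU^p\Z.
\]
The last integral is $o(\e^{n-2})$, because $\int_{\R^n}U^pZ=0$. Outside $B_{\delta/\e}$ we have $V\Z=O_\delta(\e^{n+2})$, so by (\ref{eq:ap1}) the integral of $vV\Z$ there is $o(\omega)$. In $B_{\delta/\e}$ we have $-(\hat LZ+VZ)=c_n\hat RZ+O(\e^n)$, and $\e^n\int_{B_{\delta/\e}}v\le C\delta^2\omega$. Hence
\begin{equation}\label{eq:p1}
\int_M\Z\mu=c_n\int_{B_{\delta/\e}}\hat RZv-\int_{\mathcal A}v\,\hat L\Z+O(\delta^2\omega)+o(\omega),
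\end{equation}
where $\mathcal A=\{\delta\le r\le2\delta\}$.

Let $\zeta_i=\chi_\delta r^{2-n}+(1-\chi_\delta)G_i$. On $\mathcal A$ we have $\hat L\Z\,dv_{\hat g}=(L_{g_i}\zeta_i+O_\delta(\e^2))dv_{g_i}$, and $|L_{g_i}\zeta_i|\le C\delta^{\frac12-n}$ by (\ref{eq:green}). We write
\[
v=\G(n(n-2)U^p)+\G(V\varphi)+\G\mu.
\]
The first term equals $\e^{n-2}(G_0+o(1))$ uniformly on $\mathcal A$, since $n\int_{\R^n}U^p=|\Sp^{n-1}|$. The second contributes $o(\omega)$ to the integral, by (\ref{eq:ap2}) with $t=2\delta/\e$. The third contributes $O(\delta^{1/2}m)$, by (\ref{eq:pot}). Green's formula gives $\int_{\mathcal A}G_0L_{g_0}\zeta_0\,dv_{g_0}=F_\delta$. So
\begin{equation}\label{eq:p2}
\int_{\mathcal A}v\,\hat L\Z=F_\delta\e^{n-2}+O(\delta^{1/2}\omega)+o(\omega).
\end{equation}

In the region $T<\rho<\delta/\e$ we split $v=U+\gamma_*+(\varphi-\tilde\gamma)$. By (\ref{eq:h})--(\ref{eq:mean}),
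\[
\int_{\partial B_t}\hat RZ(U+\gamma_*)=-\frac{\I_*(h_*)+O(\theta^2\eta(t))}t.
\]
By (\ref{eq:R}) and (\ref{eq:ap2}), the integral of $|\hat RZ(\varphi-\tilde\gamma)|$ on $B_s\smallsetminus B_{s/2}$ is at most $C\theta^2\eta(s)+C(\e s)^2m$. Integrating in $t$ and summing in $s$, we find
\begin{equation}\label{eq:p3}
\int_{B_{\delta/\e}\smallsetminus B_T}\hat RZv=-\I_*(h_*)\log\frac\delta{\e T}+O\big((T^{-1/4}+\delta^{1/4})\omega\big).
\end{equation}
Finally, (\ref{eq:mean}) gives $\int_{B_T}\hat RZv=\int_{B_T}(\hat R\varphi-q(h)U)Z\,dy+o(\omega)$. Together with (\ref{eq:p1})--(\ref{eq:p3}), this proves the claim.
\end{proof}

\section{A description of the correction term $\gamma$}\label{sec:gamma}

Let $H\in\V_k$. Its restriction $K$ to $\Sp^{n-1}$ is a tangential trace-free tensor, and on $\Sp^{n-1}$ we have
\begin{equation}\label{eq:K}
\dv H=\dv K,\qquad S(H)=\dv\dv K,\qquad|\partial H|^2=|\nabla K|^2+(k^2+2)|K|^2.
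\end{equation}
In particular $S(H)$ is orthogonal to the spherical harmonics of degree $0$ and $1$.

\begin{lem}\label{lem:gamma}
Let $H\in\V$ have degree $k$. The problem
\begin{equation}\label{eq:gamma}
\Delta\gamma+V\gamma=c_nS(H)U,\qquad\gamma(\infty)=\gamma(0)=0,\quad\nabla\gamma(0)=0
\end{equation}
has a unique solution. It has the form $\gamma=\Gamma(y)(1+|y|^2)^{-n/2}$, where $\Gamma$ is a polynomial of degree at most $k+2$.
\end{lem}

\begin{proof}
This is the correction term of \cite{KMS}; we recall its construction. Let $X=1+|y|^2$. The polynomial $S(H)$ is a sum of terms $YX^j$, where $Y$ is a homogeneous harmonic polynomial of degree $\ell\ge2$ and $\ell+2j\le k-2$. We compute
\[
(\Delta+V)(YX^{-\sigma})=-2\sigma(n+2\ell-2\sigma-2)YX^{-\sigma-1}+\big(n(n+2)-4\sigma(\sigma+1)\big)YX^{-\sigma-2}.
\]
Take $\sigma=\frac n2-l$ with $0\le l\le j+2$. The first coefficient never vanishes, and the second vanishes for $l=0$. So $\Delta+V$ maps the span of the functions $YX^{l-n/2}$ onto the span of the functions $YX^{l-1-n/2}$, which contains $YX^jU$. Uniqueness follows from (\ref{eq:nondeg}).
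\end{proof}

For $H=\sum_kH_k\in\V$, with $H_k\in\V_k$ and $\gamma$ as above, we define
\[
\I(H)=a\int_{\R^n}q(H)UZ-\sum_kk\int_{\R^n}S(H_k)U\gamma.
\]
The integrals converge because $\deg H<a$. This is the Pohozaev quadratic form of the Yamabe equation, restricted to the degrees which produce no logarithmic term.

\begin{thm}[{\cite[Appendix]{KMS}; see also \cite[Section 4]{BM2}}]\label{thm:KMS}
If $n\le24$, then $\I(H)>0$ for every $H\in\V\smallsetminus\{0\}$.
\end{thm}

\begin{lem}\label{lem:I}
For $H\in\V$ we have
\[
c_n\int_{\R^n}\big(q(H)U-S(H)\gamma\big)Z+\frac1a\int_{\R^n}V\xi\gamma^2=\frac{c_n}a\,\I(H).
\]
\end{lem}

\begin{proof}
Let $\mathcal D=y\cdot\nabla+a$, so that $\mathcal DU=-aZ$, and let
\[
f=(\mathcal D+2)(S(H)U)=\sum_kkS(H_k)U-aS(H)Z.
\]
Applying $\mathcal D+2$ to (\ref{eq:gamma}) we get $(\Delta+V)\mathcal D\gamma-2V\xi\gamma=c_nf$. We multiply by $\gamma$ and integrate. Since
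\[
\int\gamma(\Delta+V)\mathcal D\gamma=c_n\int S(H)U\,\mathcal D\gamma=-c_n\int f\gamma,
\]
we obtain $\int V\xi\gamma^2=-c_n\int f\gamma$, which is the claim.
\end{proof}

The next lemma holds without an upper bound on the dimension.

\begin{lem}\label{lem:hom}
If $a\ge2$ is an integer, $\I_*$ is positive definite on $\V_a$. If $n\ge9$, $\I$ is positive definite on $\V_2\oplus\V_3$.
\end{lem}

\begin{proof}
For $H\in\V_k$, (\ref{eq:K}) gives
\[
\int_{\Sp^{n-1}}q(H)=\frac{k^2}4\|K\|^2+B(K),\qquad B(K)=\frac14\|\nabla K\|^2+\frac12\|K\|^2-\frac12\|\dv K\|^2,
\]
with $L^2$ norms. We expand $K$ in tensor spherical harmonics, which diagonalize all these forms. On transverse traceless tensors $B\ge0$. On Lie derivatives of the metric along divergence free fields $B=0$. In both cases $\dv\dv K=0$.

The remaining harmonics are the trace-free Hessians of eigenfunctions with eigenvalue $\lambda=\ell(\ell+n-2)$. Only $2\le\ell\le k-2$ can occur, since $S(H)$ has degree $k-2$. For these harmonics, with $\beta=\frac{n-2}{n-1}=4c_n$,
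\[
\frac{\|\nabla K\|^2}{\|K\|^2}=\lambda-2n+2,\quad\frac{\|\dv K\|^2}{\|K\|^2}=\beta(\lambda-n+1),\quad\frac{\|\dv\dv K\|^2}{\|K\|^2}=\beta\lambda(\lambda-n+1).
\]
For $k=a$ their contribution to $4\I_*$ is therefore $\|K\|^2$ times
\[
a^2+\lambda-2\beta\lambda+\frac{\beta^2\lambda(\lambda-n+1)}{\lambda+a^2}=\frac1{\lambda+a^2}\Big(a^2-\frac\lambda{n-1}\Big)^2.
\]
This is positive because $\lambda<3a^2$, and the first claim follows.

For $k=2,3$ the third type of harmonic does not occur. So $S(H_k)=0$, and $\int_{\Sp^{n-1}}q(H_k)>0$ unless $H_k=0$. The mixed term vanishes by parity. Since $aUZ=-U\mathcal DU$, an integration by parts gives $\I(H_2+H_3)=\sum_{k=2}^3k\int q(H_k)U^2$, which proves the second claim.
\end{proof}

We denote by $W_H$ the linearization of the Weyl tensor at the Euclidean metric in the direction $H$. The following fact is also used in \cite{B1}.

\begin{lem}\label{lem:inj}
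Let $n\ge4$, $k\ge2$ and $H\in\V_k$. If $W_H=0$, then $H=0$.
\end{lem}

\begin{proof}
The linearized curvature tensor satisfies $R'_{ikjl}y_ky_l=-\frac12k(k+1)H_{ij}$, so $\mathrm{Ric}'(y,y)=0$. If $W_H=0$, the linearized Cotton tensor vanishes. Then the linearized Schouten tensor is the Hessian of a homogeneous polynomial $\psi$ of degree $k$, and
\[
0=\mathrm{Ric}'(y,y)=(n-2)k(k-1)\psi+|y|^2\Delta\psi.
\]
On homogeneous polynomials $|y|^2\Delta$ has nonnegative eigenvalues. Hence $\psi=0$, so $R'=0$ and $H=0$.
\end{proof}

\section{The sign condition: case $n\le23$}\label{sec:23}

Given $H\in\V$ and the solution $\gamma$ of (\ref{eq:gamma}), consider the variation of $g_S$ given by
\[
\dot g=U^{2/a}\Big(H+\frac{2\gamma}{aU}|dy|^2\Big)\qquad\text{on }\Sp^n\smallsetminus\{\infty\}.
\]
Equation (\ref{eq:gamma}) says that the first variation of the scalar curvature vanishes. Let $E'$ and $W'$ be the first variations of the trace-free Schouten tensor and of the Weyl tensor. Norms and integrals on $\Sp^n$ refer to $g_S$. This section and the next are devoted to the following result.

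\begin{prop}\label{prop:sign}
Let $H\in\V$ be such that $E'\in L^2(\Sp^n)$. If $n\le24$, or if $\deg H\le3$, then
\[
\int_{\Sp^n}\xi|E'|^2\ge0.
\]
\end{prop}

\subsection{Reduction to the Weyl tensor}

\begin{lem}\label{lem:weyl}
Let $H\in\V\smallsetminus\{0\}$ have degree $k$, and assume $E'\in L^2(\Sp^n)$. Then $2k<n-4$ and
\begin{equation}\label{eq:EW}
4(n-2)(n-3)\int_{\Sp^n}\xi|E'|^2=\int_{\R^n}|W_H|^2\frac{|y|^2-1}{(1+|y|^2)^{n-3}}\,dy.
\end{equation}
\end{lem}

\begin{proof}
Note that $n\ge7$, since $\V\ne\{0\}$. We use the coordinates $z=y/|y|^2$. By Lemma \ref{lem:gamma}, $\dot g=\dot g_0+O(|z|^{1-k})$, with the corresponding bounds for the derivatives, where $\dot g_0$ is homogeneous of degree $-k$. Up to a multiple of $|dz|^2$, the tensor $\dot g_0$ is the image of $H_k$ under the inversion. The leading parts $E_0,W_0$ of $E',W'$ are the Euclidean linearizations in the direction $\dot g_0$, and they are homogeneous of degree $-k-2$.

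Suppose $2k\ge n-4$. Then $E'\in L^2$ forces $E_0=0$, so the linearized Ricci tensor of $\dot g_0$ vanishes. By the Bianchi identities, the components of $W_0$ are harmonic in $\R^n\smallsetminus\{0\}$. Their degree lies in $(2-n,0)$, so they vanish. By conformal covariance $W_{H_k}=0$, which contradicts Lemma \ref{lem:inj}. Thus $2k<n-4$.

For the identity we use the divergence free tensor of the Gauss--Bonnet--Chern mass, as in \cite{GWWu}. Let $\Omega$ be the first variation of $R_{ijkl}-4(g_{ik}g_{jl}-g_{il}g_{jk})$. This tensor vanishes for $g_S$, so $\Omega$ satisfies both Bianchi identities with respect to $g_S$. Denoting by $\wedge$ the Kulkarni--Nomizu product, we have $\Omega=W'+E'\wedge g_S$, and the Ricci contraction of $\Omega$ is $(n-2)E'$. By the contracted Bianchi identities, the tensor $\Pi=\Omega-(n-2)E'\wedge g_S$ is divergence free. Moreover
\[
\langle\Pi,\Omega\rangle=|W'|^2-4(n-2)(n-3)|E'|^2.
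\]
On the other hand, the formula for the variation of the curvature tensor gives
\[
\langle\Pi,\Omega\rangle=-2\,\Pi^{ijkl}\big(\nabla_i\nabla_k\dot g_{jl}+4(g_S)_{ik}\dot g_{jl}\big).
\]
We multiply by $\xi$ and integrate by parts twice on $\{|z|>s\}$. The interior term vanishes because $\nabla^2\xi+4\xi g_S=0$. The boundary terms are $O(s^{n-4-2k})$, and they tend to zero with $s$. So $\int_{\Sp^n}\xi\langle\Pi,\Omega\rangle=0$. Since $|W'|^2dv_{g_S}=|W_H|^2(1+|y|^2)^{4-n}dy$, we get (\ref{eq:EW}).
\end{proof}

\subsection{The radial integrals}

By Lemma \ref{lem:weyl}, $W_H$ is a polynomial of degree less than $\frac{n-8}2$. Its even and odd parts contribute separately to (\ref{eq:EW}). On a ray from the origin, each component of these parts has the form $|y|^jf(|y|^2)$, where $f$ is a polynomial and $j=0$ or $j=1$ respectively. This leads to the quadratic forms
\begin{equation}\label{eq:form}
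f\mapsto\int_0^\infty f(t)^2(t-1)\,d\nu_j,\qquad d\nu_j=t^{\beta-1}(1+t)^{3-n}dt,\quad\beta=\frac n2+j,
\end{equation}
defined for $2\deg f+j<\frac{n-8}2$.

\begin{lem}\label{lem:hankel}
The form (\ref{eq:form}) is positive definite if $n\le23$, and also if $n=24$ and $j=1$. In every dimension it is positive on nonzero constants.
\end{lem}

\begin{proof}
We apply Sylvester's criterion in the basis $1,t,t^2,\dots$. Let $N-1$ be an admissible degree. Then the moments of $\nu_j$ up to order $2N-1$ are finite. Let $\pi_N$ be the monic polynomial of degree $N$ which is $\nu_j$-orthogonal to all polynomials of lower degree. Heine's formula reads
\[
\det\Big(\int t^{k+l}(t-x)\,d\nu_j\Big)_{0\le k,l<N}=(-1)^N\pi_N(x)\det\Big(\int t^{k+l}d\nu_j\Big)_{0\le k,l<N}.
\]
The left hand side is positive at $x=0$. So the $N$-th leading minor of (\ref{eq:form}) has the sign of $\pi_N(1)/\pi_N(0)$. By the Rodrigues formula for Jacobi polynomials,
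\[
\pi_N(t)/\pi_N(0)={}_2F_1(-N,N+\beta+3-n;\beta;-t).
\]
Writing $(x)_l$ for the rising factorial, the minor thus has the sign of
\[
\sum_{l=0}^N\binom Nl(N+\beta+3-n)_l\,(\beta+l)_{N-l}.
\]
For $n\le24$ only $N\le4$ occurs, and the values of the sum are
\[
\begin{array}{c|cccc}
&N=1&N=2&N=3&N=4\\\hline
j=0&4&40-n&24(26-n)&3(n^2-210n+4424)\\
j=1&6&68-n&30(38-n)&3(n^2-298n+8472)
\end{array}
\]
For $n\le24$ all the entries are positive, except the one with $j=0$, $N=4$, $n=24$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sign} for $n\le23$ and for $\deg H\le3$]
We integrate the right hand side of (\ref{eq:EW}) along rays and apply Lemma \ref{lem:hankel}. If $\deg H\le3$, the polynomials $f$ are constant.
\end{proof}

\section{The sign condition: case $n=24$}\label{sec:24}

In this dimension the form (\ref{eq:form}) with $j=0$ has one negative direction, so we cannot argue on each ray separately. We compensate for it by means of the second Bianchi identity. We denote by $\langle\cdot\rangle$ the average on $\Sp^{23}$.

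\begin{lem}\label{lem:bianchi}
Let $n=24$ and $H\in\V_4$. Write $W_H=|y|^2\bar W+Y$, where $\bar W$ is constant and the components of $Y$ are harmonic quadratic forms. Then $\langle|Y|^2\rangle\ge\frac1{50}|\bar W|^2$.
\end{lem}

\begin{proof}
In this proof repeated indices are not summed. The Weyl tensor and the curvature tensor have the same components with four distinct indices. So, for distinct $i,j,k,l,s$,
\[
\partial_s(W_H)_{ijkl}+\partial_i(W_H)_{jskl}+\partial_j(W_H)_{sikl}=0.
\]
We apply $\partial_s$, add over the $20$ admissible values of $s$, and use $\Delta Y=0$. This gives
\[
40\,\bar W_{ijkl}=\sum_{s\in\{i,j,k,l\}}Y_{ijkl,ss}-\sum_{s\notin\{i,j,k,l\}}\big(Y_{jskl,is}+Y_{sikl,js}\big).
\]
There are $44$ terms on the right. As $(i,j,k,l)$ varies, no ordered sextuple of indices appears twice. Let $\sum'$ denote the sum over distinct $i,j,k,l$. By the Cauchy--Schwarz inequality,
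\[
1600\,{\sum}'\,\bar W_{ijkl}^2\le44\,|\partial^2Y|^2=44\cdot2n(n+2)\langle|Y|^2\rangle=54912\,\langle|Y|^2\rangle.
\]
This holds in every orthonormal frame.

The algebraic Weyl tensors form an irreducible representation of $O(n)$ of dimension $\frac1{12}n(n+1)(n+2)(n-3)$. Keeping only the components with four distinct indices is the orthogonal projection onto a subspace of dimension $2\binom n4$. By Schur's lemma, the average of $\sum'\bar W_{ijkl}^2$ over all frames is
\[
\frac{(n-1)(n-2)}{(n+1)(n+2)}|\bar W|^2\ge\frac34|\bar W|^2.
\]
Since $1200/54912>1/50$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sign} for $n=24$]
The odd part of $W_H$ is covered by Lemma \ref{lem:hankel}. The even part is $\sum_{k=0}^3W^{(k)}$, where $W^{(k)}=W_{H_{2k+2}}$ is homogeneous of degree $2k$. For $0\le k\le6$,
\[
\int_0^\infty t^k(t-1)\,d\nu_0=\frac{2(k+2)(11+k)!\,(7-k)!}{20!}.
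\]
So, up to a positive factor, the contribution of the even part to (\ref{eq:EW}) is $\langle\mathcal M(W^{(0)},\dots,W^{(3)})\rangle$. Here $\mathcal M(x_0,\dots,x_3)$ is the quadratic form, applied to each tensor component, with matrix
\[
\begin{pmatrix}7&18&52&182\\18&52&182&819\\52&182&819&5096\\182&819&5096&49504\end{pmatrix}.
\]
The form is positive definite on $\{x_1=0\}$. Minimizing with $x_1$ fixed, we find
\[
\mathcal M(x_0,x_1,x_2,x_3)\ge-\frac{19}{556}x_1^2,\qquad\mathcal M(0,x_1,x_2,x_3)\ge\frac{10621}{1760}x_1^2\ge6x_1^2.
\]
On $\Sp^{23}$ we split each $W^{(k)}$ into its average and a part with zero average. The second part vanishes for $k=0$. For $k=1$ the two parts are the tensors $\bar W$ and $Y$ of Lemma \ref{lem:bianchi}. Therefore
\[
\langle\mathcal M(W^{(0)},\dots,W^{(3)})\rangle\ge-\frac{19}{556}|\bar W|^2+6\langle|Y|^2\rangle\ge\Big(\frac6{50}-\frac{19}{556}\Big)|\bar W|^2\ge0.\qedhere
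\]
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We return to the blowing up sequence of Section \ref{sec:prel}. First we pass to the limit in equation (\ref{eq:D}). Set $\kappa=2n\alpha+\frac{b_0}{2n}>0$.

\begin{lem}\label{lem:D}
Let $\omega_i>0$ satisfy $m\le C\omega_i$, and suppose that $2|E|^2/\omega_i\to f$ locally uniformly in $\R^n$. Then, along a subsequence, $D/\omega_i\to D_\infty\ge0$ locally uniformly. The functions $f$ and $D_\infty$ are integrable on $\Sp^n$, and for some $\tau\ge0$
\[
\kappa\int_{\Sp^n}D_\infty=\int_{\Sp^n}f+\tau,\qquad(\kappa+4n)\int_{\Sp^n}\xi D_\infty=\int_{\Sp^n}\xi f+\tau.
\]
\end{lem}

\begin{proof}
Since $0\le aDv^p\le\mu$, the sequence $D/\omega_i$ is bounded in $L^1_{\rm loc}$. By (\ref{eq:D}) and elliptic estimates, it subconverges to a nonnegative solution of $(\kappa-\Delta_{g_S})D_\infty=f$ on $\Sp^n\smallsetminus\{\infty\}$. A nonnegative supersolution extends across a point as an integrable supersolution. So $(\kappa-\Delta_{g_S})D_\infty$ is a finite nonnegative measure on $\Sp^n$, equal to $f\,dv_{g_S}$ plus a mass $\tau$ at $\infty$. We test it with $1$ and with $\xi$, recalling that $-\Delta_{g_S}\xi=4n\xi$ and $\xi(\infty)=1$.
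\end{proof}

\begin{prop}\label{prop:m}
Along a subsequence, $m\le C\theta^2$ and $|h_*|=o(\theta)$.
\end{prop}

\begin{proof}
Suppose that $m/\theta^2\to\infty$. On a fixed ball $B_t$, the norm $\|\varphi\|_{C^2}$ tends to zero and is $O(\theta+m)$. Distinguishing the cases $m\le\theta$ and $m>\theta$, we get on $B_t$
\[
\mathcal N+|E|^2\le C_t\big(\theta^2+\|\varphi\|^2_{C^2(B_t)}\big)=O(\theta^2)+o(m)=o(m).
\]
So Lemma \ref{lem:D} applies with $\omega_i=m$ and $f=0$, and $\mu/m\to aD_\infty U^p$ locally uniformly. Let
\[
m_1=a\int_{\R^n}\varrho^{2-n}D_\infty U^p\,dy\in[0,1].
\]
We have $ZU^pdy=\xi\,dv_{g_S}$ and $U\ge\varrho^{2-n}$. We split $M$ into $B_t$ and its complement, use (\ref{eq:Zsign}) on the latter, and let $t\to\infty$. This gives
\[
\liminf_{i\to\infty}\frac1m\int_M\Z\mu\ge a\int_{\Sp^n}\xi D_\infty+\frac{1-m_1}C\ge\frac{\kappa\,m_1}{\kappa+4n}+\frac{1-m_1}C\ge c_0,
\]
with $c_0>0$ independent of $\delta$. On the left of (\ref{eq:poho}), the third term is nonnegative by Lemma \ref{lem:hom}, while the second and the fourth are $o(m)$. Hence $c_0\le C(T^{-1/4}+\delta^{1/4})$, which is false for $T$ large and $\delta$ small.

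Thus $m\le C\theta^2$ along a subsequence. Now (\ref{eq:poho}), with $T$ and $\delta$ fixed, gives $\I_*(h_*)|\log\e|\le C\theta^2$. By Lemma \ref{lem:hom}, $|h_*|=o(\theta)$.
\end{proof}

We will use the positive mass theorem in the following form. It is due to Schoen and Yau \cite{SY1} in low dimensions; for arbitrary dimension see \cite{SY2,BW} and the account in \cite[Section 1]{GKMW}.

\begin{thm}\label{thm:PMT}
A complete scalar-flat manifold of dimension $n\ge3$ with one end, asymptotically flat of order greater than $\frac{n-2}2$, has nonnegative ADM mass. The mass vanishes only for the Euclidean space.
\end{thm}

\begin{lem}\label{lem:mass}
Suppose that $g_0=\exp h^0$ with $h^0=O(r^{d+1})$, and that $M$ is not conformally diffeomorphic to the round sphere. Then $\lim_{\delta\to0}F_\delta>0$.
\end{lem}

\begin{proof}
We argue as in \cite{B1}. Since $L_{g_0}r^{2-n}=O(r^{d+1-n})$, the function $\Theta=r^{n-2}G_0$ equals $1+O(r^{a+1/4})$, with the corresponding bounds for the derivatives. In the coordinates $z=x/|x|^2$, the scalar-flat metric $G_0^{2/a}g_0$ has the form $\Theta^{2/a}\exp\tilde h$, where
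\[
\tilde h=O(|z|^{-d-1}),\qquad\tilde hz=0,\qquad\tr\tilde h=O(|z|^{-n}).
\]
So it is asymptotically flat of order $a+\frac14$.

Consider its ADM flux integral on $\{|z|=1/\delta\}$. The terms which are at least quadratic in $(\Theta-1,\tilde h)$ tend to zero with $\delta$. So do the terms linear in $\tilde h$, because $z_j\partial_l\tilde h_{jl}=-\tr\tilde h$. What remains is
\[
\frac{2(n-1)}a\,\delta^{3-n}\int_{\Sp^{n-1}}(\partial_r\Theta)(\delta\,\cdot)=\frac{2(n-1)}aF_\delta+o(1).
\]
Hence $\lim F_\delta$ is a positive multiple of the mass. The metric is not Euclidean, since $M$ is not conformal to the sphere. Theorem \ref{thm:PMT} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the solutions are not uniformly bounded above, and take a sequence as in Section \ref{sec:prel}. By Proposition \ref{prop:m}, along a subsequence,
\[
\frac h\theta\to H=\sum_kH_k\in\V\ \text{ in }C^\infty_{\rm loc},\qquad\frac{\e^{n-2}}{\theta^2}\to\beta_0,\qquad\beta_0+\sum_k|H_k|^2=1.
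\]
If $n\ge25$ and (ii) holds, then $H=0$: indeed all the $h_k$ vanish, as we see by applying Lemma \ref{lem:inj} to the first nonzero one. If $n\ge25$ and (iii) holds, then $\theta\ge|h_2|/2+|h_3|/2\ge\e^3/C$, so $\deg H\le3$. Thus in every case the alternative in Proposition \ref{prop:sign} is satisfied. Moreover, by Theorem \ref{thm:KMS} and Lemma \ref{lem:hom}, $\I(H)>0$ unless $H=0$.

By (\ref{eq:ap1}), (\ref{eq:phi}) and the bound $m\le C\theta^2$, the functions $\varphi/\theta$ converge in $C^3_{\rm loc}$ to the solution $\gamma$ of (\ref{eq:gamma}). Consequently, locally uniformly,
\[
\frac{\hat R}\theta\to S(H),\qquad\frac{\mathcal N}{\theta^2}\to\frac{V\gamma^2}{aU},\qquad\frac E\theta\to E'.
\]
We apply Lemma \ref{lem:D} with $\omega_i=\theta^2$ and $f=2|E'|^2$. It shows that $E'\in L^2(\Sp^n)$. Then, by Proposition \ref{prop:sign},
\begin{equation}\label{eq:Dsign}
\int_{\Sp^n}\xi D_\infty\ge\frac2{\kappa+4n}\int_{\Sp^n}\xi|E'|^2\ge0.
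\end{equation}
On the left of (\ref{eq:poho}) we drop the logarithmic term and the integral of $\Z\mu$ outside $B_T$, which are nonnegative. We divide by $\theta^2$, let $i\to\infty$, and then let $T\to\infty$. By Lemma \ref{lem:I},
\[
\frac{c_n}a\I(H)+a\int_{\Sp^n}\xi D_\infty+\beta_0F_\delta\le C\delta^{1/4}.
\]
In view of (\ref{eq:Dsign}), for all small $\delta$ we have
\begin{equation}\label{eq:final}
\frac{c_n}a\I(H)+\beta_0F_\delta\le C\delta^{1/4}.
\end{equation}

If $\beta_0=0$, then $H\ne0$, and (\ref{eq:final}) fails as $\delta\to0$. If $\beta_0>0$, then $\theta\le C\e^a$. Since also $|h_*|=o(\theta)$, we get $\e^{-k}|h_k|\to0$ for $2\le k\le d$. These limits are the Taylor coefficients of $h^0$, so $h^0=O(r^{d+1})$. Now Lemma \ref{lem:mass} and $\I(H)\ge0$ contradict (\ref{eq:final}).

We have proved that $u\le C$. By Lemma \ref{lem:der}, all the derivatives of $\log u$ are uniformly bounded. It remains to exclude a sequence with $\max u_i\to0$. In that case $u_i/\max u_i$ would subconverge smoothly to a positive function $\tilde u$, and by scaling $\tilde g=g_{\tilde u}$ would have $Q_{\tilde g}=0$. Then $P_{\tilde g}1=0$, so $\int_MP_{\tilde g}\psi\,dv_{\tilde g}=0$ for every $\psi$. Write $g_{u_1}=e^{2w}\tilde g$ and define $\psi$ by (\ref{eq:psi}) below. By conformal covariance, $P_{\tilde g}\psi=Q_{g_{u_1}}e^{\frac{n+4}2w}>0$, a contradiction.
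\end{proof}

\section{Appendix: proofs of Lemma \ref{lem:liouville} and Lemma \ref{lem:der}}

For a metric $e^{2w}|dx|^2$ on an open subset of $\R^n$ we set
\begin{equation}\label{eq:psi}
\psi=\frac2{n-4}e^{\frac{n-4}2w}\ \text{ if }n\ne4,\qquad\psi=w\ \text{ if }n=4.
\end{equation}
In every dimension $\psi$ is an increasing function of $w$. We have $Je^{2w}=-\Delta w-a|\nabla w|^2$, and $e^{aw}$ is superharmonic when $J\ge0$. Moreover
\begin{equation}\label{eq:f}
f:=-\Delta\psi=e^{\frac{n-4}2w}\big(Je^{2w}+|\nabla w|^2\big),\qquad-\Delta f=Qe^{\frac{n+4}2w}.
\end{equation}

Liouville theorems for the cases $b=0$ and $b_0=0$ are due to Lin \cite{Lin} and to Lu \cite{Lu}. The assumption $J\ge2n$ allows a short common proof, based on the moving planes method of \cite{CGS,Lin}.

\begin{proof}[Proof of Lemma \ref{lem:liouville}]
Fix $x_0\in\R^n$. We pull the metric back by $x\mapsto x_0+x/|x|^2$, and we still denote by $e^{2w}|dx|^2$ the resulting metric on $\R^n\smallsetminus\{0\}$. Since
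\[
-\Delta e^{\frac n2w}=\frac n2e^{\frac n2w}\big(Je^{2w}-|\nabla w|^2\big),
\]
the function $z=f-\frac bne^{\frac n2w}$ satisfies
\begin{equation}\label{eq:z}
-\Delta z=\frac b2e^{2w}f+b_0e^{\frac{n+4}2w}.
\end{equation}
We have $z>0$, because $J\ge2n>b/n$. So $z$ and $e^{aw}$ are positive and superharmonic. It follows that near the origin $w$ is bounded below, and $f\ge z$ is bounded below by a positive constant. By (\ref{eq:f}), $f(x)=|x|^{2-n}Y(x/|x|^2)$ with $Y$ smooth and $Y(0)>0$.

For $\lambda>0$ let $x^\lambda$ be the reflection of $x$ in the plane $\{x_1=\lambda\}$. Put $\Sigma_\lambda=\{x_1>\lambda\}\smallsetminus\{0^\lambda\}$ and $f_\lambda(x)=f(x^\lambda)$, and similarly for the other functions. Consider the property
\begin{equation}\label{eq:mp}
f_\lambda\ge f\quad\text{in }\Sigma_\lambda.
\end{equation}
It holds for $\lambda$ large, by the expansion of $f$ at infinity \cite[Lemma 2.3]{CGS} and by the positive lower bound for $f$ on bounded sets.

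Assume (\ref{eq:mp}) for some $\lambda$. Then $\psi_\lambda-\psi$ is superharmonic in $\Sigma_\lambda$ and vanishes on the plane. It is bounded below; for $n=3$ this uses $\psi=-C|x|+O(1)$ at infinity. By the Phragm\'en--Lindel\"of principle, $w_\lambda\ge w$. By (\ref{eq:z}), $z_\lambda-z$ is then superharmonic, and in the same way it is nonnegative. If it vanishes identically, (\ref{eq:z}) gives $w_\lambda\equiv w$. Otherwise the Hopf lemma, and a comparison near infinity with the harmonic function $(x_1-\lambda)|x-\lambda e_1|^{-n}$, give some $c>0$ with
\begin{equation}\label{eq:hopf}
f_\lambda-f\ge z_\lambda-z\ge c\,(x_1-\lambda)(1+|x|)^{-n}\quad\text{in }\Sigma_\lambda.
\end{equation}
In this case (\ref{eq:mp}) persists for nearby values of $\lambda$. Near $0^\lambda$ this follows from (\ref{eq:hopf}) and the continuity of $f$ at $0^\lambda$. Away from $0^\lambda$ it follows from (\ref{eq:hopf}) because the quotient $(f_\lambda-f)(1+|x|)^n/(x_1-\lambda)$ is continuous in $(\lambda,x)$ up to the plane and up to $x=\infty$. For the continuity at infinity, observe that the Kelvin transform of $f$ centered at $\lambda e_1$ is smooth near its center, jointly with $\lambda$.

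So in each direction there are two possibilities: either $w$ is symmetric about a plane which misses the origin, or $w_\lambda\ge w$ holds down to $\lambda=0$. If the second occurs in all directions, $w$ is radial. Otherwise $w$ extends smoothly to the origin, and the argument applies to all real $\lambda$. Since $f\to0$ at infinity, the planes must stop, and we find a plane of symmetry orthogonal to each direction. All these planes contain the barycenter of a fixed superlevel set of $w$, so $w$ is radial about that point.

In both cases the original metric has, near $x_0$, a group of isometries which fixes $x_0$ and acts on the tangent space as $O(n)$. Hence $E(x_0)=0$. Since $x_0$ is arbitrary, the metric is Einstein. Then $J$ is constant and $\alpha J^2=bJ+b_0$, so $J=2n$. In the original coordinates the Hessian of $e^{-w}$ is a multiple of the identity, and the claim follows.
\end{proof}

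\begin{proof}[Proof of Lemma \ref{lem:der}]
Write $g_u=e^{2w}g$. Equation (\ref{eq:P}) takes the form
\[
\Delta_g^2w=\mathcal F+be^{2w}\big(J_g-\Delta_gw-a|\nabla w|^2\big)+b_0e^{4w}.
\]
Here $\mathcal F$ is a universal polynomial in $\nabla w,\nabla^2w,\nabla^3w$, in the curvature of $g$ and in its derivatives, and it scales like $\Delta_g^2w$. Let
\[
\Lambda=\max_M\,\max\big\{1+e^w,\ |\nabla w|,\ |\nabla^2w|^{1/2},\ |\nabla^3w|^{1/3}\big\}.
\]
If we replace $(g,w)$ by $(\Lambda^2g,w-\log\Lambda)$, the right hand side becomes uniformly bounded. Interior estimates on unit balls, applied to $w$ minus its value at the center, give $|\nabla^jw|_g\le C_j\Lambda^j$ for every $j\ge1$.

It remains to show that $\Lambda\le C(1+\max e^w)$. If this fails, we rescale as above at points where $\Lambda$ is attained, and we subtract the value of $w$ at those points. In the limit we get a nonconstant smooth function $w$ on $\R^n$ such that $e^{2w}|dx|^2$ has $J\ge0$ and $Q=0$. By (\ref{eq:f}), $f$ is harmonic and nonnegative, hence constant. It is positive, since $\nabla w\not\equiv0$. So the mean of $\psi$ on $\{|x|=t\}$ equals $\psi(0)-ft^2/(2n)$ with $f>0$.

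On the other hand $e^{aw}$ is positive and superharmonic, so $e^{aw}\ge C^{-1}|x|^{2-n}$ for $|x|\ge1$. This gives $\psi\ge-C|x|$ there, a contradiction.
\end{proof}

\end{document}
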